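# Biased walks on Galton–Watson trees: a singularity of the speed at the simple random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v(\lambda)$ be the speed of the $\lambda$-biased random walk on a supercritical Galton–Watson tree whose offspring law has finite mean, generating function $f$ and extinction probability $q$. Lyons, Pemantle and Peres asked whether $v$ is real-analytic.

We show that the answer is no: $v$ is analytic at $\lambda=1$ if and only if every vertex has at least two children. In every other case, $v$ has an asymptotic expansion $\sum v_n(1-\lambda)^n$ as $\lambda\uparrow1$, with $\limsup(|v_n|/n!)^{1/n}=1/(2\pi|\log f'(q)|)$. This contradicts a theorem stated by Bowditch and Tokushige. The proof embeds the tree in a process of cut trees and bounds the increments of this process by a contraction.

## 1 Introduction

This paper concerns the regularity, as a function of the bias, of the speed of a random walk on a Galton–Watson (GW) tree.

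Let $\nu$ be an offspring variable with mean $m\in(1,\infty)$, generating function $f$ and extinction probability $q$. Set
$$r=f'(q)\in[0,1).$$
Note that $r=0$ if and only if $\nu\ge2$ almost surely.

From a vertex with $k$ children, the $\lambda$-biased walk moves to the parent with probability $\lambda/(\lambda+k)$, and to each child with probability $1/(\lambda+k)$. Give the root an artificial parent, at which the walk is reflected. Let $\beta$ be the probability, given the tree, that the walk started at the root never visits this parent.

**Theorem 1.1** (Lyons, Pemantle & Peres [9]; Aïdékon [2, Theorem 1.1 and Lemma 4.2]). *Let $\lambda\in(r,m)$. On survival, the distance from the root at time $n$, divided by $n$, converges a.s. to a constant $v(\lambda)>0$. Moreover $\mathbb E[\mathbf 1_{\beta>0}/(\lambda-1+\beta)]<\infty$, and*
$$v(\lambda)=\mathbb E\left[\frac{(\nu-\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\right]\Big/\ \mathbb E\left[\frac{(\nu+\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\right],\tag{1.1}$$
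*where the $\beta_i$ are i.i.d. copies of $\beta$, independent of $\nu$.*

The law of $\beta$ depends on $\lambda$ and is not explicit, so (1.1) does not by itself answer the following question from [10, Section 2]:

*Is $v$ a real-analytic function of $\lambda$?*

### 1.1 Main result

The value $\lambda=1$, which gives the simple random walk, always lies in $(r,m)$.

**Theorem 1.2.**

*(i) The speed is analytic on $(r,1)$. If $r=0$, it is also analytic at $\lambda=1$.*

*(ii) If $r>0$, there are real numbers $(v_n)_{n\geq 0}$ such that, for every $n$,*
$$v(\lambda)=\sum_{i<n}v_i(1-\lambda)^i+O\big((1-\lambda)^n\big)\qquad\text{as }\lambda\uparrow1,$$
*and they satisfy*
$$\limsup_{n\to\infty}\left(\frac{|v_n|}{n!}\right)^{1/n}=\frac1{2\pi\log(1/r)}.\tag{1.2}$$
*In particular, $v$ is not analytic at $\lambda=1$.*

**Remark 1.3.** Part (ii) covers every tree with leaves, and every leafless tree with $\mathbb P(\nu=1)>0$. No moment beyond the mean is assumed.

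### 1.2 On the origin of the singularity

Call a *pipe* a path whose inner vertices have degree two once all finite subtrees are removed. A pipe of length $M$ has probability of order $r^M$. Its Green function has poles at $\lambda=e^{\pm2\pi\mathrm i/M}$, and these accumulate at $1$. The difficulty is to show that the rest of the tree does not cancel their contribution.

Our approach to this resembles that of Mailler & Marckert [11]. They view a family of trees as a process in a time parameter. They bound its increments by a decomposition at the root, in which the increment reappears with a coefficient smaller than one.

Here the tree at time $\ell$ is cut wherever its Green function is about to diverge at frequency $\pi/\ell$. Our cut trees are not GW trees, but their increments obey a recursion of the same kind. This gives increments of order $r^\ell$ with no polynomial loss, which is precise enough to exclude cancellation.

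### 1.3 Discussion of the related literature

**Discussion on regularity.** Differentiability of $v$ was proved by Tokushige [15] for leafless trees and $\lambda<1$, and by Bowditch & Tokushige [6] in the regime of the central limit theorem. Schwarzfischer [14] linearises the fixed point equation of $\beta$ to prove that $v'<0$ when $\nu\ge4$. The derivative at $m$ was computed in [5].

**Discussion on analyticity.** The closest work is [7], whose Theorem 1 states that $v$ is analytic wherever it is positive. Theorem 1.2(ii) shows that this is false when $r>0$. The argument in Section 3 of the arXiv version of [7] constructs real-analytic approximations that converge uniformly on compact *real* intervals. This proves continuity, but not analyticity, since every continuous function is such a limit.

**Discussion on the tools.** That rare regions can destroy analyticity is an idea of Griffiths [8]. On GW trees, pipes are known to cause stretched exponential return probabilities; see Piau [13] and Müller & Stern [12]. The operator in Section 3.1 is that of the Ihara–Bass formula [4], and the angles in Section 3.4 are Prüfer variables. Integral recursions for transforms, like that of Section 4.4, go back at least to [1].

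## 2 Three examples

### 2.1 The binary tree

Let $\nu\in\{0,2\}$ have mean $m\in(1,2]$, so that $r=2-m$. For $m=2$, the speed is the rational function $(2-\lambda)/(2+\lambda)$. For every $m<2$, it is not analytic at $1$.

### 2.2 The Poisson tree

For the Poisson law with mean $m>1$, we have $r=mq$, the solution in $(0,1)$ of $re^{-r}=me^{-m}$. The speed on the local limit of a supercritical Erdős–Rényi graph is therefore never analytic at $1$.

### 2.3 A solvable limit

This example lies outside our hypotheses and serves only as an illustration. Take $\nu=1$ with probability $r$, and $\nu=\infty$ otherwise. Then $\beta=(\lambda-1)/(\lambda^L-1)$ with $L\geq 1$ geometric. Formula (1.1) becomes a fractional linear function of
$$\mathbb E\left[\frac{\beta_0+\beta_1}{\lambda-1+\beta_0+\beta_1}\right]=1-(1-r)^2\sum_{M\ge2}r^{M-2}\Big(M\coth\frac{Mt}2-\coth\frac t2\Big),$$
where $t=\log\lambda$. The coefficient of $t^{2n-1}$ has modulus of order $(2\pi)^{-2n}\sum_Mr^MM^{2n}$, in agreement with (1.2).

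**Open question.** When $r>0$, is $v$ analytic at any point of $(1,m)$?

## 3 Proof of Theorem 1.2

### 3.1 The speed in terms of Green functions

On survival, the vertices with an infinite line of descent form a GW tree, the *backbone*, with generating function
$$\hat f(s)=\frac{f(q+(1-q)s)-q}{1-q}=\sum_{k\ge1}p_ks^k.$$
Its mean is $m$, and $p_1=r$. Finite subtrees do not affect $\beta$. Let $S_k$ be a sum of $k$ independent copies of the variable $\beta$ of the backbone, and set
$$\varphi_k=\mathbb E\big[S_k/(\lambda-1+S_k)\big].$$
The classical recursion $\beta\overset{(d)}=S/(\lambda+S)$, with $S=\beta_1+\dots+\beta_\nu$, gives $\lambda\varphi_1=\sum_kp_k\varphi_k$. Since $\varphi_1$ is finite by Theorem 1.1,
$$(\lambda-r)\varphi_1=\sum_{k\ge2}p_k\varphi_k.$$

By exchangeability, we may replace $\nu\beta_0$ by $S$ in (1.1). Splitting according to whether $\beta_0$ and $S$ vanish, we get
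$$\mathbb E\frac{S}{\lambda-1+\beta_0+S}=(1-q)^2\sum_kp_k\frac{k\varphi_{k+1}}{k+1}+q(1-q)\lambda\varphi_1,$$
$$\mathbb E\frac{\beta_0}{\lambda-1+\beta_0+S}=(1-q)^2\sum_kp_k\frac{\varphi_{k+1}}{k+1}+q(1-q)\varphi_1.$$
Hence, for $\lambda\in(r,m)$,
$$v=\frac{\sum_{k\ge2}n_k\varphi_k}{\sum_{k\ge2}d_k\varphi_k},\qquad n_k=p_{k-1}\frac{k-1-\lambda}k,\qquad d_k=p_{k-1}\frac{k-1+\lambda}k+\frac{2\lambda q\,p_k}{(1-q)(\lambda-r)}.\tag{3.1}$$

For $k\ge2$, let $T_k$ be the tree whose root $o$ has no parent and $k$ children, each carrying an independent backbone. Set $B=\deg-2\ge0$. Given a function $V$ on the vertices, the *weight* of a nearest-neighbour path $(x_0,\dots,x_n)$ is
$$\prod_{i=0}^n\big(\deg x_i+V(x_i)\big)^{-1}.$$
Let $G_V(x,x')$ be the total weight of the paths from $x$ to $x'$, and let $G=G_0$. A *loop* is a path with $x_n=x_0$. We take
$$V=\varepsilon^2+yB,\qquad\varepsilon=\lambda^{-1/4}-\lambda^{1/4},\qquad y=\lambda^{-1/2}-1=\frac{\varepsilon^2}2+\varepsilon\sqrt{1+\frac{\varepsilon^2}4},$$
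so that $\deg+V=(\deg+\lambda-1)/\sqrt\lambda$.

Consider a loop at $x\ne o$ that stays in the subtree of $x$. The probability that the biased walk follows this loop and then steps to the parent of $x$ is $\sqrt\lambda$ times its weight. These loops therefore have total weight $(1-\beta_x)/\sqrt\lambda$, where $\beta_x$ is the variable $\beta$ of that subtree. Decomposing loops at $o$ into excursions gives $G_V(o,o)=\sqrt\lambda/(\lambda-1+S_k)$. The denominator is positive because $\beta_x\geq 1-\lambda$, $\beta_x>0$ and $k\geq 2$. Thus
$$\varphi_k=1+\frac{1-\lambda}{\sqrt\lambda}\,\mathbb E\,G_V(o,o)\quad\text{on }T_k.\tag{3.2}$$

**Proof of Theorem 1.2(i).** If $(X_n)$ is the simple random walk on $T_k$ started at $o$, then
$$G_V(o,o)=\frac1k\sum_{n\ge0}\mathrm E\Big[\prod_{i=0}^n\omega(X_i);\,X_n=o\Big],\qquad\omega=\frac{\sqrt\lambda\,\deg}{\deg+\lambda-1}.$$
For real $\lambda_0\in(r,1)$, we have $\omega\le2\sqrt{\lambda_0}/(1+\lambda_0)<1$. So $|\omega|$ stays below a constant smaller than $1$ on a complex neighbourhood of $\lambda_0$.

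If $r=0$, only $k\ge3$ appears in (3.1), and all degrees are at least $3$. The mean of $2^{-\mathrm{dist}(o,X_n)/2}$ is then multiplied by at most $2\sqrt2/3$ at each step. Hence $\mathrm P(X_n=o)\le(2\sqrt2/3)^n$, while $|\omega|\le1.01$ on a complex neighbourhood of $1$.

In both cases the $\varphi_k$ extend holomorphically, with a bound independent of $k$, and (3.1) concludes. ∎

From now on $r>0$. We write $C$ for constants that may change from line to line.

### 3.2 Formal series and the key estimate

For a formal series $F=\sum c_ns^n$ and $w>0$, set
$$\|F\|_w=\sum_{n\geq 0}|c_n|\frac{w^n}{n!},\qquad\mathcal B_w=\{F:\|F\|_w<\infty\}.$$
We write $\ll$ for coefficientwise inequality. The next lemma is proved in Section 4.1.

**Lemma 3.1.** *The space $\mathcal B_w$ is a Banach algebra containing all convergent series. Its elements with non-zero constant term are invertible. If $F\in\mathcal B_w$ and $h(s)=s+O(s^2)$ is convergent, then $F\circ h\in\mathcal B_w$.*

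Let $\xi,\eta$ be formal variables. Expanding the weights gives a series with non-negative coefficients,
$$\mathcal G:=G_{-\xi-\eta B}=\sum_{n\ge0}\big(G(\xi+\eta B)\big)^nG.$$
On $T_k$, define
$$F_k(\xi,\eta)=\mathbb E\,\mathcal G(o,o),\qquad E_k(\varepsilon)=F_k\big(-\varepsilon^2,-y(\varepsilon)\big),\qquad M_k(s)=F_k\Big(s^2,\frac s{1-s}\Big).$$
The coefficients of $y(\varepsilon)$ have modulus at most $1$, so $\|E_k\|_w\le\|M_k\|_w$. Set
$$w_0=\pi\log(1/r).$$

**Proposition 3.2.** *For $w\in[w_0/2,w_0)$, we have $\|M_2\|_w<\infty$ and*
$$\|M_k\|_w+\|M_k'\|_w\le Ck\,(w_0-w)^{-5/2}\qquad\text{for all }k\ge3.$$

**Proof strategy.** We first show that pipes give $\|E_2\|_w$ the larger order $(w_0-w)^{-3}$, and deduce the theorem. The proposition is proved in Sections 3.4 to 3.6.

### 3.3 Proposition 3.2 implies Theorem 1.2(ii)

**The expansion exists.** For $\lambda<1$ we have $V\ge0$. Iterating the resolvent identity $G=G_V+GVG_V$ gives, entrywise,
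$$\Big|G_V-\sum_{i<n}(-GV)^iG\Big|\le(GV)^nG.$$
By Proposition 3.2, each coefficient of $F_k$ is $O(k)$. So $E_k$ is the asymptotic expansion of $\mathbb E\,G_V(o,o)$ as $\varepsilon\downarrow0$, with remainders $O(k\varepsilon^n)$.

Since $\sum kp_k<\infty$, formulas (3.1) and (3.2) show that $v$ has an asymptotic expansion $\mathsf v(\varepsilon)$, whose constant term is positive. By Lemma 3.1,
$$\mathsf v\in\mathcal B_w\quad\text{for every }w<w_0.\tag{3.3}$$

**The contribution of pipes.** In $T_2$, let $L,L'\ge1$ be the distances from $o$ to the first vertex of degree at least $3$ on each side. Each pair with $L+L'=M$ has probability $(1-r)^2r^{M-2}$.

On the $M-1$ inner vertices of this pipe, $G$ dominates entrywise the Green matrix $G^{(M)}$ of the segment killed at its ends. This matrix is positive definite, with largest eigenvalue $(2\sin(\pi/2M))^{-2}\ge(M/\pi)^2$. Summing over the position of $o$,
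$$[\xi^i]F_2(\xi,0)=\mathbb E\,G^{i+1}(o,o)\ge(1-r)^2\sum_{M\ge2}r^{M-2}\operatorname{Tr}\big(G^{(M)}\big)^{i+1}.$$
It follows that
$$\|F_2(-\varepsilon^2,0)\|_w\ge C^{-1}\sum_{M\ge2}r^MM^2\cosh(wM/\pi)\ge C^{-1}(w_0-w)^{-3}.\tag{3.4}$$

**The other terms are smaller.** Choose $k\geq 2$ with probability proportional to $p_{k-1}/k$. The resulting tree $T_k$ is the unimodular GW tree. It satisfies the mass transport principle [3]: $\mathbb E\sum_x\Psi(o,x)=\mathbb E\sum_x\Psi(x,o)$ for every non-negative isomorphism-invariant function $\Psi$ of the tree and two vertices.

We have $\partial_\eta\mathcal G=\mathcal GB\mathcal G$ and $\partial_\xi\mathcal G=\mathcal G^2$, and $\mathcal G$ is symmetric. Applying the principle to each coefficient of $\mathcal G(o,x)^2B(x)$ gives
$$\sum_{k\ge2}\frac{p_{k-1}}k\,\partial_\eta F_k=\sum_{k\ge3}\frac{p_{k-1}}k(k-2)\,\partial_\xi F_k.$$
Therefore
$$F_2(\xi,\eta)-F_2(\xi,0)\ll\eta\,\partial_\eta F_2\ll\frac{2\eta}r\sum_{k\ge3}p_{k-1}\partial_\xi F_k.$$
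After substituting $\xi=s^2$ and $\eta=s/(1-s)$, we have $2s\,\partial_\xi F_k\ll M_k'$. Hence
$$M_2(s)-F_2(s^2,0)\ll\frac1{r(1-s)}\sum_{k\ge3}p_{k-1}M_k'(s).$$
The left side dominates the moduli of the coefficients of $E_2-F_2(-\varepsilon^2,0)$. The right side has norm $O((w_0-w)^{-5/2})$. With (3.4), this gives
$$\|E_2\|_w\ge C^{-1}(w_0-w)^{-3}\quad\text{for }w<w_0\text{ close to }w_0.\tag{3.5}$$

**The speed inherits the divergence.** Suppose that $\mathsf v\in\mathcal B_{w_1}$ for some $w_1>w_0$. The series $e_k=n_k-\mathsf vd_k$ then satisfy $\|e_k\|_{w_1}\le C(p_{k-1}+p_k)$. With $\chi=(1-\lambda)/\sqrt\lambda=2\varepsilon+O(\varepsilon^2)$, formulas (3.1) and (3.2) give
$$e_2E_2=-\sum_{k\ge3}e_kE_k-\frac1\chi\sum_{k\ge2}e_k.$$
The last sum has no constant term. Division by $\varepsilon$ maps such elements of $\mathcal B_{w_1}$ into $\mathcal B_{w_0}$, so the last term belongs to $\mathcal B_{w_0}$.

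At $\lambda=1$ we have $n_2=0$ and $d_2\ge r>0$, so $e_2$ is invertible. Proposition 3.2 now gives $\|E_2\|_w=O((w_0-w)^{-5/2})$, which contradicts (3.5).

Together with (3.3), this shows that $\sup\{w:\mathsf v\in\mathcal B_w\}=w_0$. The variables $\varepsilon$ and $(1-\lambda)/2$ are analytic functions of each other, with derivative $1$ at $0$. By Lemma 3.1 the supremum is the same in the variable $(1-\lambda)/2$, which is (1.2). ∎

### 3.4 A process of cut trees

Fix a depth $N$; all bounds will be uniform in $N$. Fix also a large integer $H$, chosen below. For each large integer time $\ell$, set
$$\alpha=\frac\pi\ell,\qquad s_\ell=2\sin\frac\alpha2,\qquad\xi=s_\ell^2,\qquad\eta=\frac{s_\ell}{1-s_\ell},\qquad\zeta=\frac{\eta-1+\cos\alpha}{\sin\alpha}.$$
As $\ell\to\infty$, $\zeta\to1$. We assume that $0.9\le\zeta\le1.1$ and $\xi,\eta<1$. Weights now refer to $V=-\xi-\eta B$.

We define a set $\mathcal K_\ell$ of *cut* vertices, working from depth $N$ towards the root. For $x\ne o$, let $g_x$ be the total weight of the loops at $x$ that stay in its subtree and avoid $\mathcal K_\ell$. If $x$ is not cut and has $k$ children, then
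$$g_x=\Big(k+1-\xi-(k-1)\eta-\sum_{i=1}^kg_i\Big)^{-1},\tag{3.6}$$
provided that the bracket is positive. We encode $g_x$ by an *effective length* $\Lambda_x\in[1,\ell)$, through
$$g_x=\frac{\sin\alpha(\Lambda_x-1)}{\sin\alpha\Lambda_x}=\cos\alpha-\sin\alpha\cot\alpha\Lambda_x.$$
Given the lengths $\Lambda_i$ of the children, put $\theta_i=\alpha\Lambda_i$, and define $\theta=\alpha U\in(0,\pi)$ by
$$\cot\theta-\zeta=\sum_{i=1}^k(\cot\theta_i-\zeta).\tag{3.7}$$
The bracket in (3.6) equals $\cos\alpha+\sin\alpha\cot\theta=\sin(\theta+\alpha)/\sin\theta$. So when $U+1<\ell$, (3.6) says that $\Lambda_x=U+1$.

**The cutting rule.** Vertices at depth $N$ are cut. A vertex $x\neq o$ of smaller depth is cut if $U+1>\ell-H$. A cut vertex has $g_x=0$ and $\Lambda_x=1$, and any other has $\Lambda_x=U+1$. In all cases,
$$1\le\Lambda_x\le\ell-H,\qquad0\le g_x\le\frac{\sin\alpha(H+1)}{\sin\alpha H}\le1+\frac1H\le2.$$

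The next two lemmas are proved in Sections 4.2 and 4.3.

**Lemma 3.3.** *There is an absolute constant $c\in(0,0.1]$ with the following property. Let $k\ge2$ and $\pi>\theta_1\ge\dots\ge\theta_k>0$. Define $\theta$ by (3.7), and let $\Theta=\theta_1+\dots+\theta_{\min(k,5)}$.*

*(i) Either $\Theta\ge(1+c)\theta$, or both $\theta_1\ge\theta$ and $\theta_1+\theta_2\ge\pi$.*

*(ii) If $\theta_1\le0.1$, then $\theta\le(\theta_i+\theta_j)/3$ for all $i\ne j$.*

*(iii) If $k\ge3$, $\Theta\le(1+c)\pi$ and $\theta_1+\frac23\theta_2\le\pi$, then $\sum_i\cot\theta_i-(k-2)\zeta\ge c/\theta_2$.*

For a vertex with $k$ children, define the event
$$\mathcal L=\Big\{\sin\alpha\sum_{i=1}^k(\cot\theta_i-\zeta)\le1\Big\}.$$

**Lemma 3.4.** *There are $A,H_0$ such that, for $H\ge H_0$ and $\ell\ge\ell_0(H)$, the following hold uniformly in $N$ and in the depth of the vertex.*

*(i) $\mathbb P(\Lambda_x\ge t)\le Ar^t$ for all $t\ge0$.*

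*(ii) A vertex $x\ne o$ of depth less than $N$ is cut with probability at most $C_Hr^\ell$.*

*(iii) Given that a vertex has $k$ children, if $Z\ge0$ depends on at most five specified subtrees among the $k$, then $\mathbb E[Z;\mathcal L]\le Ck^{-5}\,\mathbb EZ$.*

### 3.5 The increments of the process

For $x\ne o$, let $\Delta_x$ be the total weight of the loops counted in $g_x$ that meet $\mathcal K_{\ell-1}$. The weights are still those of time $\ell$.

**Lemma 3.5.** *One can choose $H$ and $\ell_0$ so that $\mathbb E\Delta_x\le Cr^\ell$ for all $\ell>\ell_0$, uniformly in $N$ and in the depth of $x$.*

The contraction comes from the following statement on the case $\xi=\eta=0$, proved in Section 4.4.

**Lemma 3.6.** *Attach to the vertices $x$ of generation $n$ of a backbone i.i.d. variables $b_x\in(0,1]$, independent of the tree, with $\mathbb E[1/b_x]\le C_0$. For each such $x$, run (3.6) with $\xi=\eta=0$, starting from the value $1$ at $x$ and $1-b_{x'}$ at every other $x'$ of generation $n$. Let $P_x$ be the product of the squared values at the $n$ strict ancestors of $x$. Then $\mathbb E\sum_xP_x\to0$ as $n\to\infty$, uniformly in the law of $b_x$ for fixed $C_0$.*

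**Proof of Lemma 3.5.** If $u$ is cut at time $\ell$, then $\Delta_u=0$. If it is cut at neither time, both $g$ and $g-\Delta$ satisfy (3.6) at $u$, so $\Delta_u=g_u(g_u-\Delta_u)\sum_i\Delta_i$. Thus, at depths less than $N$,
$$\Delta_u\le2\cdot\mathbf 1_{u\in\mathcal K_{\ell-1}}+g_u^2\sum_i\Delta_i.\tag{3.8}$$

Let $x$ be a descendant of $u$, $n$ generations below it. Replace $g_x$ by an arbitrary value in $[0,1+1/H]$, and rerun the recursion with its cutting rule. Let $\Pi_x$ be the supremum, over this value, of the product of $g^2$ along the path from $u$ to the parent of $x$. Then $\Pi_x\le4^n$, and $\Pi_x$ does not depend on the subtree of $x$. We claim that $n$, $H$ and $\ell_0$ can be chosen so that
$$\mathbb E\sum_x\Pi_x\le\tfrac12.\tag{3.9}$$

Put $b_x=1-g_x$ if $\Lambda_x\le\ell/40$, and $b_x=1$ otherwise. Then $1/b_x\le2\Lambda_x$, so $\mathbb E[1/b_x]$ is bounded in terms of $A$ and $r$ only. By Lemma 3.6, we can fix $n$ such that $\mathbb E\sum_xP_x\le1/4$.

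Condition on the shape of the first $n$ generations below $u$. By Lemma 3.4(i), the probability that $b_x=1-g_x$ for all $x$ tends to $1$ as $\ell\to\infty$. The recursion (3.6) is increasing in the $g_i$, and cutting only lowers the values.

Without cutting, the values are uniformly continuous near the compact set where $\xi=\eta=0$ and all initial values lie in $[0,1]$, because every bracket in (3.6) is at least $1$ on this set. Hence, on the above event, $\Pi_x\le P_x+o(1)$ as $\ell,H\to\infty$. These estimates are uniform in $N$ and in the depth. We sum over shapes by dominated convergence, since $4^n$ times the size of generation $n$ is integrable. This proves (3.9).

Let $D\le2$ be the maximum of $\mathbb E\Delta_u$ over all depths. Iterate (3.8) $n$ times, stopping at depth $N$, where $\Delta=0$. Lemma 3.4(ii), independence and (3.9) give $D\le Cr^\ell+D/2$. ∎

### 3.6 Conclusion: proof of Proposition 3.2

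It remains to say when the root of $T_k$ is cut. Let $\Gamma$ be the total weight of the loops at $o$ that avoid $\mathcal K_\ell$. If $o$ is not cut, then
$$\Gamma^{-1}=k-\xi-(k-2)\eta-\sum_ig_i=\sin\alpha\Big(\sum_i\cot\theta_i-(k-2)\zeta\Big),$$
provided that this is positive. The following rules ensure that it is.

- For $k=2$, cut $o$ if $\Lambda_1+\Lambda_2>\ell-1$. Otherwise $\Gamma^{-1}\ge\sin\alpha\sin(\theta_1+\theta_2)\ge\sin^2\alpha$. So $\Gamma\le\ell^2$.
- For $k\ge3$, cut $o$ if $\mathcal L$ holds and the sorted angles violate the hypotheses of Lemma 3.3(iii). Outside $\mathcal L$ we have $\Gamma\le1$. By that lemma, in all cases $\Gamma\le1+C\Lambda_{(2)}\mathbf 1_{\mathcal L}$, where $\Lambda_{(2)}$ is the second largest length.

Let $\Delta_o$ be the total weight of the loops at $o$ that avoid $\mathcal K_\ell$ and meet $\mathcal K_{\ell-1}$. As in (3.8),
$$\Delta_o\le\Gamma\,\mathbf 1_{o\in\mathcal K_{\ell-1}}+\Gamma^2\sum_i\Delta_i.$$
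For $k=2$, Lemma 3.4(i) gives $\mathbb P(o\in\mathcal K_{\ell-1})\le C\ell r^\ell$. With Lemma 3.5, this gives $\mathbb E\Delta_o\le C\ell^4r^\ell$.

Now let $k\ge3$. For every $i$, we have $\Lambda_{(2)}\le\max_{l\ne i}\Lambda_l$. By Lemmas 3.4 and 3.5 and independence,
$$\mathbb E\Big[\Gamma^2\sum_i\Delta_i\Big]\le2k\,\mathbb E\Delta_1+C\sum_i\sum_{l\ne i}\mathbb E[\Lambda_l^2\Delta_i;\mathcal L]\le Ckr^\ell.$$
Use primes for time $\ell-1$. If $o\in\mathcal K_{\ell-1}$, then $\mathcal L'$ holds, together with one of two events.

- Some set of $\min(k,5)$ children has total length $\sum\Lambda_i'>(1+c)(\ell-1)$. By Lemma 3.4(i) and (iii), this occurs with $\mathcal L'$ with probability at most $Cr^{(1+c/2)\ell}$. Since $\Gamma\le C\ell$, it contributes $O(r^\ell)$.
- For some $i\ne j$, we have $\Lambda_i'+\frac23\Lambda_j'>\ell-1$. Bound $\Gamma$ by $C\sum_{l\ne i}\Lambda_l$, apply Lemma 3.4(iii), and integrate over $\Lambda_i'$. The contribution is at most $Cr^\ell\max_{j,l}\mathbb E[\Lambda_l\,r^{-2\Lambda_j'/3}]$. This is $O(r^\ell)$ by Lemma 3.4(i) and Hölder's inequality with exponents $5$ and $5/4$.

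Therefore
$$\mathbb E\Delta_o\le Ckr^\ell\qquad(k\ge3).\tag{3.10}$$

Let $M_k^N$ be the part of $M_k$ coming from loops that do not reach depth $N$. It increases coefficientwise to $M_k$. For a fixed tree and $\ell$ large, the lengths stay bounded and only the vertices of depth $N$ are cut. So each of these loops has a first time $\ell\ge\ell_0$ at which it avoids $\mathcal K_\ell$.

Sorting loops by this time gives $M_k^N=\sum_{\ell\ge\ell_0}M_{k,\ell}$, where each series has non-negative coefficients. We have $M_{k,\ell}(s_\ell)\le\mathbb E\Delta_o$ for $\ell>\ell_0$, and $M_{k,\ell_0}(s_{\ell_0})=\mathbb E\Gamma\le C$.

Stirling's formula gives $\max_n(1+n^2)t^n/n!\le C(1+t)^{3/2}e^t$. Also $1/s_\ell\le\ell/\pi+1$. For $k\ge3$, (3.10) therefore gives
$$\|M_k^N\|_w+\|(M_k^N)'\|_w\le C\sum_\ell M_{k,\ell}(s_\ell)\max_n\frac{(1+n^2)(w/s_\ell)^n}{n!}\le Ck\sum_\ell\ell^{3/2}e^{-(w_0-w)\ell/\pi}.$$
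This is at most $Ck(w_0-w)^{-5/2}$. For $k=2$, there is an extra factor $\ell^4$, and the sum is still finite. Let $N\to\infty$. ∎

## 4 Remaining proofs

### 4.1 Proof of Lemma 3.1

The norm is a weighted $\ell^1$ norm. It is submultiplicative because $(i+j)!\ge i!\,j!$, and it is finite on convergent series.

Polynomials are dense, and $\|s^n\|_w^{1/n}\to0$. So, with complex coefficients, the only character of $\mathcal B_w$ is $F\mapsto F(0)$. Gelfand's criterion gives the claim on inverses.

Finally, the coefficients of $h$ are dominated in modulus by those of $s/(1-Cs)$. Hence
$$\|h^n\|_w\le\sum_{j\geq 0}\binom{n+j}j\frac{C^jw^{n+j}}{(n+j)!}=e^{Cw}\frac{w^n}{n!},$$
and $\|F\circ h\|_w\le e^{Cw}\|F\|_w$. ∎

### 4.2 Proof of Lemma 3.3

Let $t,t'>0$ with $t+t'<\pi$, and set $\sigma=\cot t+\cot t'>0$. Then $\cot(t+t')=(\cot t\cot t'-1)/\sigma\le\sigma/4-1/\sigma$. Since $3\sigma/4+1/\sigma\ge\sqrt3$,
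$$\cot t+\cot t'-\zeta\ge\cot(t+t')+0.6.\tag{4.1}$$
An angle $\theta_i\le0.7$ contributes a positive term to (3.7), since $\cot0.7>1.1$. If $\Theta\le3.5$, this applies to every $i\ge5$.

**(i)** If $\Theta>3.5$, then $\Theta\ge1.1\theta$. So assume $\Theta\le3.5$, and let $\delta>0$ be a small absolute constant.

- Suppose $\theta\le0.35$. If $\theta_1>0.7$, then $\Theta\ge2\theta$. Otherwise all terms in (3.7) are positive, so every $\theta_i\ge\theta$, and again $\Theta\ge2\theta$.
- Suppose $\theta\ge\pi-\delta$. At most four terms in (3.7) are negative, so $\theta_1>2.8$ if $\delta$ is small enough. Then $\theta_2<0.7$, and all terms but the first are positive. It follows that $\theta_1\ge\theta$ and that $\cot\theta_1+\cot\theta_2\le\cot\theta+\zeta<0$. The latter gives $\theta_1+\theta_2>\pi$.
- Suppose $0.35\le\theta\le\pi-\delta$. Either $\Theta\ge\pi$, or iterating (4.1) gives $\cot\theta\ge\cot\Theta+0.6$. In both cases, compactness gives $\Theta\ge(1+c)\theta$ for some absolute $c>0$.

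**(ii)** All terms in (3.7) are positive, and $\cot t\ge1/t-t$ on $(0,1]$. Thus
$$\frac1\theta\ge\cot\theta\ge\cot\theta_i+\cot\theta_j-\zeta\ge\frac4{\theta_i+\theta_j}-1.3\ge\frac3{\theta_i+\theta_j}.$$

**(iii)** Define $\theta'$ by (3.7) from $\theta_2,\dots,\theta_k$. The quantity to bound is $\cot\theta_1+\cot\theta'$.

If $\theta_2\le0.1$, then $\cot\theta'\ge2/\theta_2-1.3\ge1.87/\theta_2$. Also $\cot\theta_1\ge-\cot(2\theta_2/3)\ge-1.5/\theta_2$. The sum is at least $1/(3\theta_2)$.

If $\theta_2>0.1$, then $\Theta'=\Theta-\theta_1$ lies in $[0.1,2.8]$, because $\Theta'\le4\Theta/5$. By (4.1), $\cot\theta'\ge\cot\Theta'+0.6$. So $\theta'\le\Theta'-c_1$ for an absolute $c_1>0$. Taking $c\le c_1/(2\pi)$, we get $0.1\le\theta_1+\theta'\le\pi-c_1/2$. Hence $\cot\theta_1+\cot\theta'\ge\sin(\theta_1+\theta')$ is bounded below by a positive absolute constant. Since $\theta_2>0.1$, it suffices to decrease $c$. ∎

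### 4.3 Proof of Lemma 3.4

Choose $A\ge1/r$ so large that
$$\frac{9A^{2/3}}{4r(1-r)}+1\le rA.\tag{4.2}$$
We argue by induction from depth $N$, where (i) is clear, towards the root. Assume (i) at all depths greater than that of $x$. In this proof, $C$ may depend on $A$, but not on $H$.

**Proof of (iii).** The variables $Y_i=\sin\alpha\,(\cot\theta_i-\zeta)$ are i.i.d. and lie in $[-2,1]$. They satisfy $Y_i\ge1/(2\Lambda_i)$ when $\Lambda_i\le\ell/40$. By the induction hypothesis, their mean is at least a positive constant for large $\ell$.

On $\mathcal L$, the sum of the $Y_i$ outside the specified subtrees is at most $11$. This event is independent of $Z$. By Hoeffding's inequality its probability is exponentially small in $k$, which gives (iii).

**Proof of (ii).** If $U\ge1$, then $\mathcal L$ holds, by (3.7). For $k\ge2$ and $1\le t\le\ell$, Lemma 3.3(i), a union bound and (iii) therefore give
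$$\begin{aligned}\mathbb P(U\ge t\mid k)&\le C\,\mathbb P\big(\Lambda_1+\dots+\Lambda_5\ge(1+c)t\big)+C\,\mathbb P(\Lambda_1\ge t,\ \Lambda_1+\Lambda_2\ge\ell)\\&\le Cr^{(1+c/2)t}+C(1+\ell-t)r^\ell.\end{aligned}\tag{4.3}$$
Here the $\Lambda_i$ are independent copies of the length of a child. The first term is bounded by the exponential Markov inequality, and the second by summing over $\lfloor\Lambda_1\rfloor$.

Taking $t=\ell-H-1$ proves (ii) for $k\ge2$. For $k=1$, we have $U=\Lambda_1$, and (ii) follows from the induction hypothesis.

**Proof of (i).** Descend from $x$ to the first vertex $u$ that has at least two children or has depth $N$. Let $J\geq 0$ be the number of steps. Then $\mathbb P(J=n)\le r^n$ and $\Lambda_x\le J+\Lambda_u$. With $\rho_j=\sup_n\mathbb P(\Lambda_u\ge j\mid J=n)$, we get, for integer $t$,
$$\mathbb P(\Lambda_x\ge t)\le r^t\sum_{j\in\mathbb Z}r^{-j}\rho_j.\tag{4.4}$$

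The lengths of the children of $u$ are stochastically dominated by i.i.d. variables $W_i$ with $\mathbb P(W_i\ge t)=\min(1,Ar^t)$. These satisfy $\mathbb E\,r^{-W_i/3}=\frac32A^{1/3}$. Put $W=1+(W_1+W_2)/3$.

If every child of $u$ has length at most $\ell/40$, Lemma 3.3(ii) bounds $U$ by a third of the total length of the first two children. The complementary event has probability at most $Cr^{\ell/40}$, since $m<\infty$. With (4.3), this gives
$$\rho_j\le\mathbb P(W\ge j)+C\,\mathbf 1_{2\le j\le\ell-H}\Big(\min\big(r^{\ell/40},r^{(1+c/2)j}\big)+(2+\ell-j)r^\ell\Big).$$
Consequently,
$$\sum_jr^{-j}\rho_j\le\frac{9A^{2/3}}{4r(1-r)}+C\sum_{j\ge2}\min\big(r^{\ell/40-j},r^{cj/2}\big)+C\sum_{d\ge H}(2+d)r^d.$$
The last sum tends to $0$ as $H\to\infty$. The previous one tends to $0$ as $\ell\to\infty$, by dominated convergence. So the last two terms total at most $1$ when $H$ and $\ell$ are large, with thresholds independent of $N$ and of the depth.

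By (4.2) and (4.4), $\mathbb P(\Lambda_x\ge t)\le Ar^{t+1}$ for integer $t$. This implies (i) for real $t$. ∎

### 4.4 Proof of Lemma 3.6

With $\xi=\eta=0$ and $b=1-g$, the recursion (3.6) reads $b=S/(1+S)$, where $S$ is the sum of the values $b$ of the children.

Let $b^{(n)}$ be the value at the root of a tree of height $n$ when no initial value is modified. The harmonic–arithmetic mean inequality gives
$$\mathbb E[1/b^{(n+1)}]\le1+\Big(\sum_kp_k/k\Big)\,\mathbb E[1/b^{(n)}].$$
So $\mathbb E[1/b^{(n)}]\le C$ for all $n$. For $t\ge0$, set $j_n(t)=1-\mathbb E\,e^{-tb^{(n)}}$ and $\mathsf e(t)=1-e^{-t}$. Then
$$\mathsf e/C\le j_n\le\mathsf e,\qquad t\,(1-j_n(t))\le\min(t,C)\le C\,\mathsf e(t).\tag{4.5}$$

Let $K\psi(t)$ be the mean of $\psi$ at a sum of a Poisson$(t)$ number of independent standard exponential variables. The positive operator $K$ satisfies
$$K[e^{-St}]=e^{-tS/(1+S)},\qquad K[te^{-St}]=\frac t{(1+S)^2}\,e^{-tS/(1+S)}.$$
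In particular $K[t]=t$ and $K\mathsf e\le\mathsf e$. Keeping only the first exponential variable gives $K[\mathsf e^2]\ge\mathsf e/3$.

Let $b^{(n,x)}$ be the value at the root when $b_x$ is replaced by $0$, and set
$$\psi_n(t)=t\,\mathbb E\sum_xP_x\,e^{-tb^{(n,x)}},\qquad\psi_0(t)=t.$$
Decomposing at the first generation gives
$$j_{n+1}=K\big[1-\hat f(1-j_n)\big],\qquad\psi_{n+1}=K\big[\hat f'(1-j_n)\,\psi_n\big].$$
For $j\in[0,1]$,
$$1-\hat f(1-j)-j\hat f'(1-j)=\sum_kp_k\,\mathbb P(\mathrm{Bin}(k,j)\ge2)\ge(1-r)j^2.$$
By (4.5), there is therefore $\delta\in(0,1)$, depending only on $C_0$ and $(p_k)$, such that
$$K\big[\hat f'(1-j_n)\,j_n\big]\le j_{n+1}-\delta\,\mathsf e\le(1-\delta)j_{n+1}.$$
Also $\hat f'(1-j)\le r+m(1-j)$, so (4.5) gives
$$K\big[\hat f'(1-j_n)\,t\big]\le rt+Cj_{n+1}.$$
By induction, $\psi_n(t)\le r^nt+a_nj_n(t)$, where $a_0=0$ and $a_{n+1}=(1-\delta)a_n+Cr^n$. Dividing by $t$ and letting $t\downarrow0$ gives $\mathbb E\sum_xP_x\le r^n+a_n$, which tends to $0$. ∎

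## References

[1] R. Abou-Chacra, P. W. Anderson and D. J. Thouless. A selfconsistent theory of localization. *J. Phys. C* 6 (1973).

[2] E. Aïdékon. Speed of the biased random walk on a Galton–Watson tree. *Probab. Theory Related Fields* 159 (2014), 597–617.

[3] D. Aldous and R. Lyons. Processes on unimodular random networks. *Electron. J. Probab.* 12 (2007).

[4] H. Bass. The Ihara–Selberg zeta function of a tree lattice. *Internat. J. Math.* 3 (1992).

[5] G. Ben Arous, Y. Hu, S. Olla and O. Zeitouni. Einstein relation for biased random walk on Galton–Watson trees. *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013), 698–721.

[6] A. Bowditch and Y. Tokushige. Differentiability of the speed of biased random walks on Galton–Watson trees. *ALEA* 17 (2020), 609–642.

[7] A. Bowditch and Y. Tokushige. The speed of a biased random walk on a Galton–Watson tree is analytic. arXiv:2006.03433.

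[8] R. B. Griffiths. Nonanalytic behavior above the critical point in a random Ising ferromagnet. *Phys. Rev. Lett.* 23 (1969).

[9] R. Lyons, R. Pemantle and Y. Peres. Biased random walks on Galton–Watson trees. *Probab. Theory Related Fields* 106 (1996), 249–264.

[10] R. Lyons, R. Pemantle and Y. Peres. Unsolved problems concerning random walks on trees. In *Classical and Modern Branching Processes*, Springer (1997).

[11] C. Mailler and J.-F. Marckert. Parametrised branching processes: a functional version of Kesten & Stigum theorem. arXiv:2106.01426.

[12] P. Müller and J. Stern. On the return probability of the simple random walk on Galton–Watson trees. arXiv:2402.01600.

[13] D. Piau. Théorème central limite fonctionnel pour une marche au hasard en environnement aléatoire. *Ann. Probab.* 26 (1998).

[14] F. Schwarzfischer. A proof of the Lyons–Pemantle–Peres monotonicity conjecture for high offspring laws. arXiv:2611.25882.

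[15] Y. Tokushige. Regularity results of the speed of biased random walks on Galton–Watson trees. arXiv:1811.04849.
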